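\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbf G}\newcommand{\LL}{\mathbf L}
\newcommand{\g}{\mathfrak g}
\newcommand{\St}{\mathrm{St}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\mathrm{vol}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Short presentations and volume]{Short presentations and volume of non-compact locally symmetric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Gelander, the fundamental group of a non-compact arithmetic manifold is carried by a bounded valence complex of size linear in the volume. We show that when the rational rank is at least $3$, size $o(\vol)$ suffices. For the degree $v$ covers of any fixed orbifold of this kind, size $(\log v)^{O(\log\log v)}$ suffices. In particular, all subgroups of index $v$ in $\SL_n(\Z)$, $n\ge4$, have presentations of length $v^{o(1)}$. This is false for $\SL_3(\Z)$.
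\end{abstract}
\maketitle

\section{Introduction and statements of the main results}

This paper is concerned with the number of simplices needed to describe the fundamental group of a locally symmetric manifold of large volume.

Let $S$ be a symmetric space of non-compact type. An $S$-orbifold is a quotient $\Lambda\backslash S$ by a lattice $\Lambda\le\mathrm{Isom}(S)$, and it is an $S$-manifold if $\Lambda$ is torsion free. The $\Q$-rank of an arithmetic $S$-orbifold is that of the $\Q$-group which defines it. It is positive exactly when the orbifold is non-compact.

\begin{defn}
A \textbf{$(d,v)$-complex} is a simplicial complex with at most $v$ vertices, in which no vertex has more than $d$ neighbours.
\end{defn}

Gelander \cite[Theorem 1.5]{G} proved that a non-compact arithmetic $S$-manifold $M$ is homotopy equivalent to a $(d,\alpha\vol(M))$-complex, with $d,\alpha$ depending only on $S$. He also proved that, apart from three spaces $S$, the group $\pi_1(M)$ of any irreducible $S$-manifold is the fundamental group of such a complex. Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} extended the first statement to compact arithmetic manifolds. We improve the order of magnitude in the second.

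\begin{thm}\label{A}
Let $M$ range over the irreducible $S$-manifolds of $\Q$-rank at least $3$.
\begin{enumerate}
\item There are a constant $d$ and a function $\omega(v)=o(v)$, depending only on $S$, such that $\pi_1(M)$ is the fundamental group of a $\big(d,\omega(\vol(M))\big)$-complex.
\item If $M$ covers an $S$-orbifold $O$ with degree $v\ge16$, then $\pi_1(M)$ is the fundamental group of a
$$\big(d,\ (\log v)^{C\log\log v}\big)\text{-complex}.$$
Here $d$ is an absolute constant and $C$ depends only on $O$.
\end{enumerate}
\end{thm}

Part (2) is the principal result. Among the covers of $O$, it replaces $\vol(M)$ by $\vol(M)^\epsilon$ for every $\epsilon>0$.

\subsection{A subpolynomial bound on the size of a minimal presentation}
The group theoretic form of (2) allows torsion.

\begin{thm}\label{B}
Let $\Lambda\le\mathrm{Isom}(S)$ be an irreducible lattice of $\Q$-rank at least $3$. There is $C=C(\Lambda)$ such that every subgroup of index $v\ge16$ in $\Lambda$ has a presentation $\langle\Sigma:W\rangle$ with relators of length at most $3$ and
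$$|\Sigma|,\ |W|\le(\log v)^{C\log\log v}.$$
\end{thm}

\begin{rem}
The bound cannot be lowered to $o(\log v)$, and the theorem fails in $\Q$-rank $2$; see Section \ref{compl}. We do not know whether the exponent $C\log\log v$ can be replaced by a constant, although it can for principal congruence subgroups of square-free level. Nor do we know whether $C$ can be chosen to depend only on $S$. Our methods say nothing about compact manifolds.
\end{rem}

The earlier sublinear bounds in higher rank of which we are aware concern generators, numbers of cells, or homology. Lubotzky and Slutsky \cite{LS} bounded the number of generators of non-uniform lattices logarithmically in the covolume. Sublinear bounds on generators and on first homology which also cover uniform lattices are in \cite{FMW,Sl}. Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG} used the rational Tits building to rebuild the low skeleta of classifying spaces. For principal congruence subgroups, their bounds on homology below the $\Q$-rank save a power of the level. The proof of Theorem \ref{A}(1) combines their idea with the tools of \cite{G} and with Benjamini--Schramm convergence \cite{7s}.

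\medskip
Here is an outline of the proof of Theorem \ref{B}. A subgroup of index $v$ contains the group $E(N)$ generated by the root elements of some level $N\le v^C$. The commutator relations among these elements define a Steinberg group $\St(N)$, which has a presentation of length $O(\log N)$. After $N$ is replaced by a fixed power, the missing relations are central (Section \ref{cent}). Few of them are needed, because the second homology of $E(N)$ is small (Section \ref{coh}). Each can be written economically (Sections \ref{fin} and \ref{prog}). We then climb back to the given subgroup using short presentations of finite groups.

Centrality of $K_2$ goes back to van der Kallen \cite{vdK}. The method of localizing and eliminating a root is taken from Lavrenov, Sinchuk and Voronetsky \cite{LSV}, and was extended to isotropic groups in \cite{Vo}. We need a version with control of the level, and we prove it in full. The use of a generic point in Lemma \ref{conj} follows Stepanov \cite{Ste}.

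\section{Notations, definitions and background}

Until the end of Section \ref{proofB} we fix $\Lambda$ as in Theorem \ref{B}. The letter $C$ denotes constants which depend only on $\Lambda$ and may change from line to line. The lattice $\Lambda$ is commensurable with the image of $\G(\Z)$, where $\G\le\SL_n$ is a simply connected, almost $\Q$-simple $\Q$-group.

Fix a maximal $\Q$-split torus. Let $\LL$ be its centralizer, $\Phi$ its root system, and $\g=\g_0\oplus\bigoplus_{\alpha\in\Phi}\g_\alpha$ the Lie algebra over $\Q$. The algebra $\g$ is simple. The system $\Phi$ need not be reduced, and it spans a real vector space of dimension at least $3$. Let $\G_\alpha\supset\LL$ be the Levi subgroup with roots $\Phi\cap\R\alpha$. We fix positive roots, and write $\Omega=U^-\LL U^+$ for the big cell.

Choose a basis $(X_i)$ of $\bigoplus_{\alpha\in\Phi}\g_\alpha$ with $X_i\in\g_{\alpha_i}$. We call $x_i(a)=\exp(aX_i)$ a \textbf{root element} with parameter $a$. If $\alpha_i,\alpha_j$ are not negatively proportional, then
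\begin{equation}\label{st}
x_i(a)x_i(b)=x_i(a+b),\qquad [x_i(a),x_j(b)]=\prod_l x_l\big(P_{ijl}(a,b)\big).
\end{equation}
The product is taken in a fixed order over those $l$ with $\alpha_l=p\alpha_i+q\alpha_j$ for integers $p,q\ge1$. After multiplying the basis by a suitable integer, the entries of $x_i(a)$ lie in $\Z[a]$, and $P_{ijl}\in ab\,\Z[a,b]$.

All rings are commutative and torsion free, but need not have a unit. For a ring $I$, the \textbf{Steinberg group} $\St(I)$ is generated by symbols $x_i(a)$, $a\in I$, subject to \eqref{st}. Each of its elements has an associated matrix. We write $\St(N)=\St(N\Z)$, and denote its image in $\G(\Z)$ by $E(N)$.

A set $\Psi\subset\Phi$ is \textbf{special} if it is the intersection of $\Phi$ with a convex cone not containing $0$. The elements $x_i(a)$ with $\alpha_i\in\Psi$ and $a\in I$ then generate a nilpotent matrix group $U_\Psi(I)$. Order the indices by a linear form which is positive on $\Psi$. By collection, every element is uniquely an ordered product, so \eqref{st} is a presentation of $U_\Psi(I)$, and $U_\Psi(I)$ embeds in $\St(I)$. For $I=N\Z$, collection needs only the commutator relations with $a,b=\pm N$. Hence:
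\begin{equation}\label{fp}
\parbox{.85\textwidth}{$\St(N)$ is presented on the $x_i(N)$ by boundedly many relators, each a bounded product of powers with exponents at most $CN^C$ in absolute value.}
\end{equation}

For a proper subspace $\Pi$ of the span of $\Phi$ and a root $\delta\notin\Pi$, the set
$$\Psi(\delta,\Pi)=\Phi\cap(\R_{>0}\delta+\Pi)$$
is special. It remains special when the roots on one ray of $\Pi$ are added. The corresponding unipotent group is normalized by every $\G_\alpha$ with $\alpha\in\Pi$.

Besides strong approximation, we use the following known results.
\begin{itemize}
\item $E(N)$ has finite index in $\G(\Z)$ \cite{R2}, and the congruence kernel of $\G(\Z)$ is finite \cite{R1}.
\item $\Lambda$ has property (T). Thus its finite index subgroups have finite abelianization, and its Schreier graphs on $v\ge2$ vertices have diameter at most $C\log v$.
\item The word length of $\gamma\in\G(\Z)$ is at most $C\log(2+\|\gamma\|)$ \cite{LMR}.
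\item The Dehn function of $\Lambda$ is quadratic \cite{LY}.
\end{itemize}

\section{Two generic identities}

\begin{lem}\label{gen}
Let $\Pi$ be a proper subspace of the span of $\Phi$, and let $\alpha_i\in\Pi$. In $\St(\tau\Q[\tau,a])$, the element $x_i(\tau^2a)$ is
\begin{enumerate}
\item a product of root elements whose roots lie outside $\Pi$;
\item a product of commutators.
\end{enumerate}
Both identities follow from the relations of the groups $U_\Psi$, where $\Psi$ is cut out by the cone on two roots $\beta,\beta'\notin\Pi$ with $\beta+\beta'\in\{\alpha_i,2\alpha_i\}$.
\end{lem}

\begin{proof}
Put $\mathfrak m=\bigoplus_{\beta\notin\Pi}\g_\beta$. Then $\mathfrak m+[\mathfrak m,\mathfrak m]$ is a non-zero ideal, so it equals $\g$. Thus $X_i$ is a sum of terms $c[X_j,X_l]$ with $c\in\Q$, $\alpha_j+\alpha_l=\alpha_i$ and $\alpha_j,\alpha_l\notin\Pi$. These two roots are linearly independent.

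Expand $[x_j(\tau),x_l(c\tau a)]$ with its factors ordered by slope. The factor $z_{pq}$ with root $p\alpha_j+q\alpha_l$ is the exponential of a rational vector times $\tau^p(\tau a)^q$. Its root lies in $\Pi$ only if $p=q$. Therefore $\exp(c\tau^2a[X_j,X_l]+\tau^4a^2Y)$ has the form (1) for some $Y\in\g_{2\alpha_i}$. Multiplying over the terms proves (1) up to a factor with root $2\alpha_i$. The same argument disposes of that factor, since $4\alpha_i$ is not a root.

For (2), multiply the two parameters by integers $m,m'$. In the abelianization we get $\sum m^pm'^qz_{pq}=0$. Hence a fixed non-zero multiple of $z_{11}$ vanishes. As $a$ may be divided by any integer, $z_{11}=0$. Now sum over the terms.
\end{proof}

\begin{lem}\label{conj}
Let $g\in\G(\Q[\G])$ be the generic point, and let $B=\Q[\G][\tau,a]$. For large $k$, the matrix $gx_i(\tau^ka)g^{-1}$ is a product of root elements with parameters in $\tau B$.
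\end{lem}

\begin{proof}
The rational root elements generate a Zariski dense subgroup of $\G$, and the translates of $\Omega$ by this subgroup cover $\G$. So there are $f_1,\dots,f_m$ generating the unit ideal of $\Q[\G]$ such that, over each $\Q[\G][1/f_j]$, the point $g$ is a product of root elements and an element of $\LL$.

Put $\sigma=f_j\tau$, and let $h$ be one of these factors. Given $e$, if $e'$ is large then $h$ conjugates a root element with parameter in $\sigma^{e'}B$ to a product of root elements with parameters in $\sigma^eB$. This is clear for $h\in\LL$, and it follows from \eqref{st} if the two roots are not negatively proportional. In the remaining case, first apply Lemma \ref{gen}(1) to the line through them.

Thus, for large $k$, every $gx_i(f_j^k\tau^kb)g^{-1}$ with $b\in B$ has the required form. Write $a=\sum f_j^kb_j$ and use additivity.
\end{proof}

Let $R$ denote either $\Z$ or one of the rings $\{(a,b)\in\Z^2:a\equiv b\bmod M\}$. Substituting $\tau=t^2$ clears the denominators in the two lemmas when $t$ is sufficiently divisible. We obtain:

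\begin{cor}\label{spec}
There are $k_0,M_0$ such that, for every such $R$ and every positive multiple $t$ of $M_0$:
\begin{enumerate}
\item $\St(t^{k_0}R)$ maps into the commutator subgroup of $\St(tR)$.
\item For $\gamma\in\G(R)$ and $a\in R$, the matrix $\gamma x_i(t^{k_0}a)\gamma^{-1}$ is a product of boundedly many root elements. Their parameters are $t$ times fixed integer polynomials in $t/M_0$, $a$ and the entries of $\gamma$.
\end{enumerate}
\end{cor}

\section{Centrality with a bounded loss of level}\label{cent}

The assumption on the $\Q$-rank enters here: a plane is a proper subspace of the span of $\Phi$. The main result of this section is Theorem \ref{central}. We first treat rings for which no level is lost.

Call a $\Q$-algebra $I$ \textbf{divisible} if it has no non-zero nilpotents and each of its elements has the form $\tau^2a$ with $\tau,a\in I$. By Lemma \ref{gen}, $\St(I)$ is then perfect, and it is generated by the root elements with roots outside any given proper subspace. Recall that for a perfect group $P$ the quotient $P/Z(P)$ has trivial center, and an automorphism of $P$ which is trivial on this quotient is trivial.

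For a unital $\Q$-algebra $A$, let $\widehat G(A)$ be generated by the groups $\G_\alpha(A)$, subject to all relations which hold in $\G(A)$ and involve only roots $\alpha$ from a single plane.

\begin{lem}\label{act}
If $J$ is a divisible $A$-algebra, then $\widehat G(A)$ acts on the quotient of $\St(J)$ by its center. For $\alpha\in\Pi$, the group $\G_\alpha(A)$ acts on the image of $U_{\Psi(\delta,\Pi)}(J)$ by matrix conjugation.
\end{lem}

\begin{proof}
Fix $\alpha$. Consider the special sets $\Psi$ cut out by cones which are invariant under translation by $\R\alpha$. Let $T$ be the colimit of the groups $U_\Psi(J)$ along inclusions. The group $\G_\alpha(A)$ acts on this diagram by conjugation, and hence on $T$.

By Lemma \ref{gen}, the map $T\to\St(J)$ is onto. Apply that lemma also to a plane $\Pi\ni\alpha$ and a root in $\Pi\setminus\R\alpha$. The relations which it uses hold in $T$. Thus $T$ is perfect, and for each such plane it is generated by the groups $U_{\Psi(\delta,\Pi)}(J)$.

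Let $x_i(a)$, $a\in J$, act on $T$ through $\G_\alpha(\Q\oplus J)$ if $\alpha_i\in\R\alpha$, and as an inner automorphism otherwise. We check \eqref{st}. If $\alpha,\alpha_i,\alpha_j$ are linearly independent, the relation holds in $T$ itself. Otherwise they lie in a plane $\Pi$. Every letter of the relation then acts on each $U_{\Psi(\delta,\Pi)}(J)$ by matrix conjugation, so the two sides agree on generators of $T$.

We have an action of $\St(J)$ on $T$ whose pullback to $T$ is conjugation. So $T\to\St(J)$ has central kernel, and $T/Z(T)=\St(J)/Z(\St(J))$. This defines the action of each $\G_\alpha(A)$. A relation lying in a plane $\Pi$ acts trivially on all the $U_{\Psi(\delta,\Pi)}(J)$, and these generate.
\end{proof}

\begin{lem}\label{local}
If $A$ is local, a word in root elements which is trivial in $\G(A)$ is trivial in $\widehat G(A)$.
\end{lem}

\begin{proof}
The groups $U^\pm(A)$ and $\LL(A)$ map to $\widehat G(A)$. So each $g=u^-lu^+\in\Omega(A)$ has a canonical lift $\hat g$. Let $x$ be a root element whose root is negative or simple. We claim that $x\hat g=\widehat{xg}$ whenever $xg\in\Omega(A)$.

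This is clear for a negative root. For a simple root $\alpha$, write $u^-=u'u''$, where $u''\in\G_\alpha$ and $u'$ involves only roots outside $\R\alpha$. By \eqref{st}, $xu'x^{-1}$ lies in the image of $U^-(A)$. The element $xu''$ lies in the big cell of $\G_\alpha$, and its factorization there is a relation of $\widehat G(A)$. Moving $l$ into place proves the claim.

The simple root spaces generate the Lie algebra of $U^+$. So we may assume that the given word $y_1\cdots y_m$ uses only negative and simple roots. Choose $u\in U^-(\Q)$ such that every $y_j\cdots y_mu$ lies in $\Omega(A)$. This is possible because each condition is open and non-empty in $U^-$ over the residue field, and $U^-(\Q)$ is Zariski dense. The claim gives $y_1\cdots y_m\hat u=\hat u$.
\end{proof}

\begin{prop}\label{div}
If $I$ is divisible, every $w\in\St(I)$ with trivial matrix is central.
\end{prop}

\begin{proof}
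Let $A=\Q\oplus I$, and let $\mathfrak p$ be a maximal ideal of $A$. By Lemma \ref{local}, $w$ is trivial in $\widehat G(A[1/s])$ for some $s\notin\mathfrak p$.

Denote non-principal ultrapowers by a star. Let $J$ be the union of the ideals $s^\nu\,{}^*\!I$ over all infinite $\nu\in{}^*\mathbb N$. It is divisible. Multiplication by $s$ is surjective on $J$, and it is injective because there are no nilpotents. So $J$ is an $A[1/s]$-algebra.

Let $P$ be the image of $\St(J)$ in ${}^*\St(I)$. A letter $x_i(b)$ of $w$ conjugates the subgroups $U_{\Psi(\delta,\R\alpha_i)}(J)$ as its matrix does, and these generate $P$. So it normalizes $P$, and its action on $P/Z(P)$ is induced by that of Lemma \ref{act}. Hence $w$ acts trivially on $P/Z(P)$, and therefore on $P$.

It follows that, for some finite $\nu$, the element $w$ commutes with all of the $x_i(s^\nu I)$. Indeed, counterexamples for $\nu=1,2,\dots$ would define an element of $P$ not commuting with $w$. The set of $r\in A$ such that $w$ commutes with all of the $x_i(rI)$ is an ideal. We have shown that it lies in no maximal ideal, so it contains $1$.
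\end{proof}

\begin{thm}\label{central}
There are $k,M_0$ with the following property. Let $R$ be as in Corollary \ref{spec}, and let $t$ be a positive multiple of $M_0$. If $w\in\St(t^kR)$ has trivial matrix, then its image in $\St(tR)$ commutes with the image of $\St(t^kR)$.
\end{thm}

\begin{proof}
We first show that for each $m$ there is $j$ such that the assertion holds for words of at most $m$ root elements, with $j!\,t^j$ in place of $t^k$. If not, choose a counterexample $(R_j,t_j)$ for every $j$. In the ultraproduct of the $R_j$, put $t=(t_j)$ and let $I$ consist of the elements divisible by $e!\,t^e$ for every finite $e$. It is a divisible $\Q$-algebra, since $(e!)^3$ divides $(3e)!$. The counterexamples define an element of $\St(I)$ with trivial matrix, and a root element, whose images in the ultraproduct of the groups $\St(t_jR_j)$ do not commute. This contradicts Proposition \ref{div}.

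Let $m_0$ bound the number of factors in Corollary \ref{spec}(2), and take $j$ for $m=2m_0+2$. Enlarge $M_0$ to a multiple of $j!$. Put $t_1=t^{j+1}$, $t_2=t_1^{k_0}$ and $t_3=t_2^{k_0}$, and let $P_e$ be the image of $\St(t_eR)$ in $\St(tR)$.

Fix a root element $y$ with parameter in $t_2R$. For $\gamma\in\G(R)$, let $W(\gamma)\in P_1$ be the word for $\gamma y\gamma^{-1}$ given by Corollary \ref{spec}(2). By the first paragraph,
$$W(1)\equiv y,\qquad xW(\gamma)x^{-1}\equiv W(x\gamma)\pmod{Z(P_1)}$$
for every root element $x$ with parameter in $t_1R$. By induction on its length, any $w\in P_1$ with trivial matrix satisfies $wyw^{-1}\equiv y$. Thus $w$ centralizes $[P_2,P_2]$, which contains $P_3$.
\end{proof}

From now on we fix $k\ge4$ and $M_0$ for which Theorem \ref{central} holds, and Corollary \ref{spec} holds with $k_0=k$.

\section{Estimating the second homology}\label{coh}

Since the congruence kernel is finite, we can choose a torsion free normal subgroup $\Gamma^*$ of finite index in $\G(\Z)$ which embeds in $\Lambda$, and whose profinite completion embeds in $\prod_p\G(\Z_p)$. Put
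$$\Delta(N)=\{\gamma\in\Gamma^*:\gamma\equiv1\bmod N\}.$$
Fix a multiple $M_1$ of $M_0^k$ such that $\Gamma_0:=E(M_1)\le\Gamma^*$. We generate $\Gamma_0$ by the $x_i(\pm M_1)$.

A \textbf{level} will mean a positive multiple of a fixed, sufficiently divisible multiple $M_2$ of $M_1$. For a level $N$ we have $E(N)\le\Delta(N)\le\Gamma_0$. The profinite completion of $\Delta(N)$ is $\prod_pK_p$. Here $K_p=\G(\Z_p)$ for $p\nmid N$, while for $p\mid N$ the group $K_p$ is the principal congruence subgroup of level $N$, a uniform pro-$p$ group. We also arrange that the primes not dividing $M_2$ are large and of good reduction.

\begin{lem}\label{contain}
For every level $N$ we have $\Delta(N^{k+1})\le E(N)$. A subgroup of index $v$ in $\Lambda$ contains $E(N)$ for some level $N\le Cv^C$.
\end{lem}

\begin{proof}
As $E(N)$ has finite index in $\Gamma^*$, it suffices to compare closures. The closure of $E(N)$ is the product over $p$ of the closed subgroups generated by the $x_i(N\Z_p)$. For $p\nmid N$ this factor is the same as for $\Gamma_0$, namely $\G(\Z_p)$. For $p\mid N$, Corollary \ref{spec}(2) shows that it contains $\exp(N^k\Z_pY_j)$, where $(Y_j)$ is a fixed basis of $\g$ consisting of $\G(\Z)$-conjugates of the $X_i$. We may assume that $\sum\Z Y_j$ contains $M_2(\g\cap M_n(\Z))$. By successive approximation, these subgroups topologically generate a group containing the principal congruence subgroup of level $N^{k+1}$.

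A subgroup of index $v$ contains $x_i(M_1a_i)$ for some $1\le a_i\le v$. Take $N=M_2\prod a_i$.
\end{proof}

\begin{lem}\label{inv}
Let $\Delta=\Delta(N)$ for a level $N$, let $\ell$ be a prime, and let $e\in H^2(\Delta;\F_\ell)$. For $\gamma\in\Gamma_0$, the class $\gamma e-e$ is inflated from the profinite completion of $\Delta$.
\end{lem}

\begin{proof}
Let $\mathcal F$ be the free group on the set $\Delta$, and let $\mathcal N$ be the kernel of $\mathcal F\to\Delta$. Dividing $[\mathcal F,\mathcal F]/[\mathcal F,\mathcal N]$ by $\ell H_2(\Delta)$ gives a central extension $\mathcal U$ of $[\Delta,\Delta]$ by the finite group $H_2(\Delta)/\ell$. The group $\G(\Z)$ acts on $\mathcal U$.

A finite central extension of a finitely generated nilpotent group splits over a subgroup of finite index, and any two splittings agree on a subgroup of finite index. So, for a sufficiently divisible $M$, there are homomorphic lifts $U_\Psi(M\Z)\to\mathcal U$ for all special $\Psi$, which are compatible with inclusions and equivariant under $U_\Psi(\Z)$. Indeed, these requirements amount to the agreement of finitely many pairs of splittings.

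Let $R=\{(a,b):a\equiv b\bmod M\}$ and $t=M_0$. Then $U_\Psi(tR)=U_\Psi(tM\Z)\rtimes U_\Psi(t\Z)$, where the second factor has diagonal parameters. So the lifts define a homomorphism
$$\St(tR)\to\mathcal U\rtimes\G(\Z).$$
The root elements with parameters in $0\times t^kM\Z$ generate in $\mathcal U$ a central extension of $E'=E(t^kM)$, with some kernel $B\le H_2(\Delta)/\ell$. By Theorem \ref{central}, $B$ commutes with the elements $x_i(t^k)\in\G(\Z)$. Hence $\Gamma_0$ fixes $B$ pointwise.

The image of $H_2(E')$ in $H_2(\Delta)/\ell$ lies in $B$, since it is computed by products of commutators of arbitrary lifts. So $\gamma e-e$ vanishes on $H_2(E')$, and by universal coefficients it restricts to zero on $[E',E']$. A class which vanishes on a subgroup of finite index is inflated from a finite quotient: divide the corresponding central extension by the normal core of a splitting.
\end{proof}

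\begin{prop}\label{H2}
Let $N$ be a level and $\Delta(N)\le E\le\Gamma_0$. Then $H_2(E;\Q)\to H_2(\Gamma_0;\Q)$ is an isomorphism, and
$$\sum_\ell\dim_{\F_\ell}\big(H_2(E)_{\rm tors}\otimes\F_\ell\big)\le C\log^4N.$$
\end{prop}

\begin{proof}
We begin with the continuous cohomology of $\prod K_p$. For $p\mid N$, the cohomology of $K_p$ with coefficients in $\F_\ell$ is trivial if $\ell\ne p$. If $\ell=p$, it is an exterior algebra on $\dim\G$ generators \cite{La}.

For $p\nmid N$ we claim that $H^1$ and $H^2$ vanish. The group $F_0=\G(\F_p)$ is perfect with trivial Schur multiplier \cite{St}, which settles the case $\ell\ne p$. For $\ell=p$ use the first congruence subgroup, whose cohomology is the exterior algebra on the coadjoint module $\g_p^*$. We have $(\g_p^*)^{F_0}=0$, and $H^1(F_0;\g_p^*)=0$, because a faithful semisimple module of bounded dimension has no $H^1$ for large $p$ \cite[Theorem E]{No}. (The center of $F_0$ has order prime to $p$.) Also $(\wedge^2\g_p^*)^{F_0}=0$, since $\g_p\otimes\overline\F_p$ is a sum of pairwise non-isomorphic irreducible orthogonal modules. The claim follows.

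Write $\Delta=\Delta(N)$, $F=\Gamma_0/\Delta$ and $V=H^2(\Delta;\F_\ell)$. By Lemma \ref{inv} and the above, $H^1(\Delta;\F_\ell)$ and each $(\gamma-1)V$ have bounded dimension, and they vanish if $\ell\nmid N$. So $V^F$ has bounded codimension in $V$.

For any finite group $F'$ and any $\F_\ell F'$-module $W$,
$$\dim H^j(F';W)\le(1+\log_2|F'|)^j\dim W,$$
as one sees from a central series of a Sylow subgroup. The Hochschild--Serre spectral sequence of $\Delta\lhd\Gamma_0$ now gives $\dim V^F\le C\log^3N$. That of $\Delta\lhd E$ then gives $\dim H^2(E;\F_\ell)\le C\log^3N$.

If $\ell\nmid N|F|$, then $H^2(E;\F_\ell)=V=H^2(\Gamma_0;\F_\ell)$. Hence the second Betti numbers of $E$ and $\Gamma_0$ agree, and the first assertion follows by transfer. Moreover $H_2(E)$ has $\ell$-torsion for at most $C\log N$ primes $\ell$. This gives the second assertion.
\end{proof}

\section{Efficient presentations of the congruence quotients}\label{fin}

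We need presentations in which relations can also be derived quickly. In this section constants may depend on $n$.

\begin{defn}
A finite group is \textbf{$(\lambda,\mu)$-efficient} if it has a presentation with at most $\mu$ generators and at most $\lambda$ relators of length at most $\mu$, such that:
\begin{itemize}
\item every element has length at most $\mu$;
\item every word of length $s$ representing $1$ can be reduced to the empty word by at most $\lambda s$ applications of relators, through words of length at most $s+\mu$.
\end{itemize}
Free insertions and cancellations are not counted.
\end{defn}

An abelian group of order at most $m\ge3$ is efficient with $\lambda,\mu\le C(\log m)^C$. Indeed, write it as a product of cyclic groups and take the elements $2^j$ of each factor as generators. The relators are the commutators, the doubling relations, and the binary expansions of the orders. The reduction is binary addition.

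\begin{lem}\label{ext}
If $A\lhd F$ is $(\lambda_1,\mu_1)$-efficient and $F/A$ is $(\lambda_2,\mu_2)$-efficient, then $F$ is efficient with
$$\lambda=\lambda_2(2\lambda_1\mu_1\mu_2)^C,\qquad\mu=C(\mu_2+\mu_1^2).$$
\end{lem}

\begin{proof}
Take the usual presentation of an extension. By replacing successive prefixes with shortest words, it suffices to treat words of length $s\le2(\mu_1+\mu_2)+1$. Keep the word in the form $uw$, where $u$ is a word in the lifted generators and $w$ is a shortest word in $A$, and follow a reduction of $u$ in $F/A$. Each of its at most $\lambda_2s$ steps creates a word in $A$. Move this word to the right across at most $s+\mu_2$ letters, shortening it after each letter. Before each shortening its length is at most $C\mu_1^2$.
\end{proof}

\begin{lem}\label{field}
For $p\nmid M_2$, the group $\G(\F_p)$ is efficient with $\lambda,\mu\le(\log p)^C$.
\end{lem}

\begin{proof}
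Call a derivation \emph{quick} if it has at most $(\log p)^C$ steps. Let $B=TU$ and $\mathsf N$ form the standard BN-pair. The group $U$ is nilpotent of bounded class, $T$ is abelian, and $\mathsf N/T$ has bounded order. By Lemma \ref{ext}, the groups $B$, $\mathsf N$ and their subgroups are efficient with the required bounds.

Start with presentations of $B$ and $\mathsf N$, and identify the two copies of $T$. For a simple root $a$, write $U=U_aU_a'$, where $U'_a$ is normalized by a representative $n_a$ of the reflection. Add the relations which give the action of $n_a$ on generators of $U_a'$. For $u\in U_a\setminus\{1\}$, let $P(u)$ be the relation
$$n_aun_a=u'tn_au''\qquad(u',u''\in U_a,\ t\in T).$$
The proof of the Bruhat decomposition rewrites the product of a generator and an element of $B\mathsf NB$ in the form $B\mathsf NB$, using boundedly many relations of these kinds. So it suffices to derive all the $P(u)$ quickly from $C\log p$ of them. Note that $P(u)$ quickly implies $P(tut^{-1})$ for $t\in T$.

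The rank one subgroup is $\SL_2(\F_q)$ or $\mathrm{SU}_3(\F_q)$, with $q\le p^C$. In the first case $T$ has at most two orbits on $U_a\setminus\{1\}$, and we are done. In the second case we argue in the spirit of \cite{HS}. Write
$$u(x,y)=\begin{pmatrix}1&x&y\\0&1&-\bar x\\0&0&1\end{pmatrix},\quad y+\bar y=-x\bar x,\qquad n_a=\begin{pmatrix}0&0&1\\0&-1&0\\1&0&0\end{pmatrix}.$$
Comparing first columns and last rows shows that in $P(u(x,y))$ both $u'$ and $u''$ have second coordinate $1/y$. Put $\zeta(u(x,y))=-y/\bar y$, an element of the cyclic group of order $q+1$. Each fibre of $\zeta$ meets at most three $T$-orbits, and $\zeta=1$ exactly when $x=0$. Fix a generator $\zeta_0$. Impose $P(u)$ for orbit representatives in the fibres over $1$ and over the $\zeta_0^{2^j}$, $2^j\le q$.

Suppose $\zeta(u(x,y))=\zeta_1\zeta_2$, with $\zeta_1,\zeta_2,\zeta_1\zeta_2\ne1$. Put $y_1=-x\bar x/(1-\zeta_1^{-1})$ and $b=y-y_1$. Then $u(x,y)=u(x,y_1)u(0,b)$ and $\zeta(u(x,y_1))=\zeta_1$. Insert $n_a^2=1$ between these two factors, and apply $P$ to each. Between the two remaining letters $n_a$ there stands, up to an element of $T$, an element with second coordinate $1/y_1+1/b=y/(y_1b)$. Its invariant is $\zeta_2$. Applying $P$ to it yields $P(u(x,y))$.

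So the cost for $\zeta_1\zeta_2$ is at most the sum of the costs for $\zeta_1$ and $\zeta_2$, plus $(\log p)^C$. Binary expansion of the exponent of $\zeta$ finishes the proof.
\end{proof}

Given a level $N$, call a quantity \textbf{small} if it is at most $(\log N)^{C\log\log N}$. A product of boundedly many small quantities is small, and the notion is unchanged when $N$ is replaced by a fixed power.

\begin{prop}\label{eff}
The group $\Gamma_0/\Delta(N)$ is efficient with small parameters.
\end{prop}

\begin{proof}
Let $D$ be $M_2$ times the product of the other primes dividing $N$. Then $\Gamma_0/\Delta(D)$ has a normal subgroup of bounded index which is a product of at most $\log_2N$ groups $\G(\F_p)$. Add the commutators of generators of distinct factors. By Lemmas \ref{ext} and \ref{field}, the group is efficient with $\lambda,\mu\le(\log N)^C$.

Put $D_j=\gcd(N,D^{2^j})$. The groups $\Delta(D_j)/\Delta(D_{j+1})$ are abelian, and $D_j=N$ after $C\log\log N$ steps. Apply Lemma \ref{ext} at each step. The parameter $\mu$ stays below $(\log N)^C$, and $\lambda$ is multiplied each time by at most $(\log N)^C$.
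\end{proof}

\section{Writing the missing relations economically}\label{prog}

A \textbf{program} over a set $\Sigma$ is a sequence of words, each of which lies in $\Sigma^{\pm1}$ or is the product of two earlier ones. It computes its last word. Repeated squaring computes $\sigma^a$ in $O(\log|a|)$ steps. Suppose that the relators of a presentation have programs of total length $L$. By adding one generator for each step, we get a presentation with $O(L)$ new generators and $O(L)$ relators of length at most $3$.

The \textbf{length} of a group element will always refer to a fixed word metric on $\Lambda$, or equivalently on $\Gamma_0$.

\begin{prop}\label{member}
Let $N$ be a level and $\Delta=\Delta(N^{k+1})$.
\begin{enumerate}
\item If $\gamma\in\Gamma_0$ and $\delta\in\Delta$ have small length, then $[\gamma,\delta]$ has a small program over the $x_i(N)$.
\item There is a small set $Y\subset\Delta$ of elements of small length, such that every element of $E(N)$ of small length has a small program over $\Sigma=\{x_i(N)\}\cup Y$.
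\end{enumerate}
\end{prop}

\begin{proof}
(1) The commutator is a product of a small number of terms $[x,\delta']$, where $x$ is a generator of $\Gamma_0$ and $\delta'\in\Delta$ has small length. By Corollary \ref{spec}(2) with $t=M_0$,
$$\delta'x\delta'^{-1}=\prod_jx_{l_j}(p_j(\delta')),\qquad x=\prod_jx_{l_j}(p_j(1))$$
for fixed integer polynomials $p_j$. Since $p_j(\delta')\equiv p_j(1)\bmod N^k$, the element $[\delta',x]$ is a bounded product of conjugates, by fixed elements, of root elements with parameters in $N^k\Z$. Apply Corollary \ref{spec}(2) again, with $t=N$. We obtain a bounded product of elements $x_l(Na)$ with $|a|\le(N\|\delta'\|)^C$, and $\log|a|$ is small.

(2) Lift the generators of an efficient presentation of $\Gamma_0/\Delta$ to elements of length at most $C\log N$. For each generator $x$ of $\Gamma_0$, choose a shortest word $w_x$ in these lifts which represents $x$ modulo $\Delta$. Let $Y$ consist of the values of the relators and the elements $xw_x^{-1}$. By Proposition \ref{eff}, an element of $\Delta$ of small length is a product of a small number of conjugates $\gamma y^{\pm1}\gamma^{-1}$, with $y\in Y$ and $\gamma$ of small length. Each equals $[\gamma,y^{\pm1}]y^{\pm1}$, so (1) applies.

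Now let $g\in E(N)$ have small length. Every element of a finite group $F$ has a program of length $O(\log^2|F|)$ over any generating set \cite{BS}. Take such a program for the image of $g$ in $E(N)/\Delta$, and lift its terms to elements of length at most $C\log N$. Each lift differs from a generator, or from a product of two earlier lifts, by an element of $\Delta$ of small length. The last lift differs from $g$ in the same way. All these differences have small programs.
\end{proof}

Let $\mathcal F$ be the free group on $\Sigma$, and let $\mathcal N$ be the kernel of $\mathcal F\to E(N)$.

\begin{prop}\label{few}
The abelian group $\mathcal A=\mathcal N/[\mathcal F,\mathcal N]$ is generated by a small number of words having small programs.
\end{prop}

\begin{proof}
Take the Reidemeister--Schreier presentation of $E(N)\le\Gamma_0$ for a geodesic spanning tree. Its generators have length at most $C\log N$, and its relators have boundedly many letters. Each element of $\Sigma$ is a product of a small number of these generators. Rewriting the presentation in terms of $\Sigma$, by Proposition \ref{member}(2), shows that $\mathcal A$ is generated by a set $\mathcal W$ of words with uniformly small programs. We must select few of them.

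Write $H_2(\Gamma_0)/{\rm torsion}=\Z^b$. Fix a central extension of $\Gamma_0$ by $\Z^b$ whose class induces the projection $H_2(\Gamma_0)\to\Z^b$. Lift the elements of $\Sigma$ to it along shortest words. Exponent sums and evaluation in this extension define a homomorphism
$$\psi:\mathcal A\to\Z^\Sigma\oplus\Z^b.$$
By Hopf's formula and Proposition \ref{H2}, its kernel is $H_2(E(N))_{\rm tors}$.

A program of length $s$ computes a word with at most $2^s$ letters, and $\Gamma_0$ has polynomial Dehn function. So the coordinates of $\psi(\mathcal W)$ are bounded by $2^L$ for a small $L$. Choose a maximal linearly independent subset of $\psi(\mathcal W)$. By Hadamard's inequality, the logarithm of the index of its span in $\psi(\mathcal A)$ is small. Adding a vector outside the span at least halves the index. So a small subset of $\mathcal W$ generates $\psi(\mathcal A)$.

The quotient of $\mathcal A$ by this subset is a quotient of $H_2(E(N))_{\rm tors}$. Any generating set of a finite abelian group $B$ contains one of size at most $\sum_\ell\dim(B\otimes\F_\ell)$. Proposition \ref{H2} completes the proof.
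\end{proof}

\section{The proofs of \ref{B} and \ref{A}(2)}\label{proofB}

Let $\Gamma\le\Lambda$ have index $v$. By Lemma \ref{contain}, $E(N_0)\le\Gamma$ for a level $N_0\le Cv^C$, and we may assume $N_0\ge v$. Put $N_{j+1}=N_j^k$ for $j=0,1,2$. Let $Y$ and $\Sigma$ be given by Proposition \ref{member} for $N=N_3$. We shall construct a presentation of $\Gamma$ with a small number of generators and relators, in which each relator has a small program.

\medskip\noindent\textbf{Step 1: a group containing $E(N_3)$.}
Let $H_0$ be generated by $\St(N_0)$ and by symbols $y\in Y$, with the following additional relations.
\begin{itemize}
\item[(a)] $yx_i(N_2)y^{-1}$ equals the word in root elements of level $N_1$ given by Corollary \ref{spec}(2).
\item[(b)] $[y,y']$ equals the word in the $x_i(N_3)$ given by Proposition \ref{member}(1).
\end{itemize}
By \eqref{fp}, this presentation has the required size. There is a natural homomorphism $H_0\to\Gamma$. Let $P_j$ be the image of $\St(N_j)$ in $H_0$. By Theorem \ref{central}, the kernel of $P_1\to\Gamma$ is central in $P_1$.

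For $y\in Y$ choose $y^\sharp\in P_3$ with the same image in $\Gamma$. We need no bound on this choice. Put $\epsilon_y=(y^\sharp)^{-1}y$. By (a), conjugation by $\epsilon_y$ takes $x_i(N_2)$ to an element of $P_1$ with the same matrix. So it multiplies each element of $P_2$ by an element of $Z(P_1)$. Hence $\epsilon_y$ centralizes $[P_2,P_2]\supset P_3$.

Let $Q=\langle\Sigma\rangle\le H_0$, and let $Z$ be the kernel of $Q\to E(N_3)$. The group $Q$ is generated by $P_3$ and the $\epsilon_y$. So $P_3$ is normal in $Q$, and $P_3\cap Z$ is central in $Q$. By (b), $Q/P_3$ is abelian, so $[Q,Z]\le P_3\cap Z$. Thus
$$[Q,[Q,Z]]=1.$$

Let $H$ be obtained from $H_0$ by adding the relators of Proposition \ref{few}. The images $\bar Q,\bar Z$ of $Q,Z$ in $H$ satisfy $\bar Z=[\bar Q,\bar Z]$. Therefore $\bar Z=1$, and $\bar Q$ maps isomorphically onto $E(N_3)$.

\medskip\noindent\textbf{Step 2: a finite quotient.}
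Let $\Theta\le E(N_3)$ be the normal core of $\Delta(N_3^{k+1})$ in $\Lambda$. It is an intersection of at most $[\Lambda:\Gamma_0]$ conjugates, so its index is at most $v^C$. By Lemma \ref{contain}, it contains some $E(N')$ with $N'\le v^C$, and with index at most $v^C$. Adding short coset representatives one at a time to the generators of $E(N')$, we obtain a generating set $\mathcal T$ of $\Theta$ which consists of at most $C\log v$ elements of length at most $C\log v$.

By \cite{BGKLP} and \cite{HS} (see also \cite{GKKL}), a finite group $F$ has a presentation of length $O(\log^3|F|)$, provided that its composition factors of Ree type ${}^2G_2(3^f)$ have bounded order. This applies to $\Gamma/\Theta$. Its large non-abelian composition factors are composition factors of subgroups of the groups $\SL_n(\F_p)$. By \cite{LP}, such a factor has bounded order or is of Lie type in characteristic $p$, and $\SL_n(\F_3)$ has bounded order.

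Thus $\Gamma/\Theta$ has a small presentation with relators of length at most $3$. Using \cite{BS} once more, enlarge it so that the image of every generator $h$ of $H$ is one of its generators. Lift all these generators to elements $g_j\in\Gamma$ of length at most $C\log v$, and let $g_{j(h)}$ correspond to $h$.

\medskip\noindent\textbf{Step 3: the presentation.}
Write the elements of $\mathcal T$ by small programs over $\Sigma$, and adjoin symbols $g_j$ to $H$. Consider the following words:
\begin{itemize}
\item $g_j^{\pm1}\theta g_j^{\mp1}$, for $\theta\in\mathcal T$;
\item the relators of $\Gamma/\Theta$, written in the $g_j$;
\item $hg_{j(h)}^{-1}$, for the generators $h$ of $H$.
\end{itemize}
The value of each in $\Gamma$ is an element of $\Theta$ of small length. Equate the word to a small program over $\Sigma$ with the same value, and call the resulting group $\Gamma'$.

The natural map $\Gamma'\to\Gamma$ is onto. By Step 1, it is injective on $\langle\Sigma\rangle$. This subgroup therefore contains a copy $\Theta'$ of $\Theta$, generated by $\mathcal T$. By the third family of relations, $\Theta'$ and the $g_j$ generate $\Gamma'$. By the first, $\Theta'$ is normal. By the second, $|\Gamma'/\Theta'|\le|\Gamma/\Theta|$. Hence $\Gamma'\cong\Gamma$, and Theorem \ref{B} is proved.\qed

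\begin{proof}[Proof of Theorem \ref{A}(2)]
Take a presentation of $\pi_1(M)$ with at most $L$ generators and at most $L$ relators of length at most $3$. Let $\mathcal R$ be a path with one vertex for each generator and a $3$-cycle attached at each vertex. In $\mathcal R\times[0,L]$, attach a disc for the $j$th relator along a loop in $\mathcal R\times\{j\}$. This loop can be chosen to have length $O(L)$ and to visit each vertex boundedly often. The resulting space has fundamental group $\pi_1(M)$. It can be triangulated with $O(L^2)$ vertices and absolutely bounded valence. Now apply Theorem \ref{B}.
\end{proof}

\section{The proof of \ref{A}(1)}

In this section constants depend only on $S$. Let $M=\Gamma\backslash S$, and write $d_\gamma(x)=d(x,\gamma x)$. Let $\iota(x)$ be the minimum of $d_\gamma(x)$ over the non-trivial unipotent elements of $\Gamma$. It is a $2$-Lipschitz function on $M$. By Lemmas 3.2 and 5.1 and Section 6 of \cite{G}, there are $\epsilon,\epsilon',\beta>0$ with the following properties.
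\begin{itemize}
\item[(i)] The unipotent elements with $d_\gamma(x)\le10\epsilon$ generate a unipotent group.
\item[(ii)] The injectivity radius is at least $\epsilon'$ wherever $\iota\ge\epsilon/2$.
\item[(iii)] Through each point with $\epsilon/2<\iota<\epsilon$ there is a unit speed geodesic $c(t)$ along which $\iota$ increases at rate at least $\beta$ for $|t|\le\epsilon/10$.
\item[(iv)] $M$ deformation retracts to $\{\iota\ge3\epsilon/4\}$ along paths on which $\iota$ increases until it reaches $3\epsilon/4$.
\end{itemize}
Put $Z=\{\epsilon/2<\iota<\epsilon\}\subset M$.

\begin{lem}
The set $Z$ is connected, and $\pi_1(Z)\to\pi_1(M)$ is an isomorphism.
\end{lem}

\begin{proof}
By (iv), the inclusion of $Z$ in $\{\iota<\epsilon\}$ is a homotopy equivalence. So it suffices to show that the pre-image of the latter set in $S$ is simply connected. It is the union of the convex sets $\{d_\gamma<\epsilon\}$, for $\gamma\ne1$ unipotent. Finitely many of them intersect if and only if the corresponding elements generate a unipotent group.

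Zariski closure maps the simplices of the nerve to the poset of non-trivial unipotent $\Q$-subgroups. The pre-image of the set of subgroups of $U$ is the full simplex on $(\Gamma\cap U)\setminus\{1\}$. So this map is a homotopy equivalence, by Quillen's fibre lemma.

We finish with the standard argument of Quillen and Bouc. Let $U^\sharp$ be the unipotent radical of the normalizer of $U$. If $U\ne U^\sharp$, the poset of subgroups $V>U$ is contracted by
$$V\ge N_V(U)\le N_V(U)U^\sharp\ge U^\sharp.$$
All such $U$ can therefore be removed, in order of increasing dimension, without changing the homotopy type. By the Borel--Tits theorem, the remaining ones are the unipotent radicals of the proper parabolic $\Q$-subgroups. So we are left with the rational Tits building, which is simply connected in $\Q$-rank at least $3$.
\end{proof}

Give $Z$ its intrinsic path metric, and put $r=\min(\epsilon,\epsilon')/100$. From any point of $Z$, move a distance $r$ along the geodesic of (iii), in the direction in which $\iota$ initially approaches $3\epsilon/4$. The ball of $M$ of radius $\beta r/2$ about the endpoint lies in $Z$. Hence intrinsic balls of radius $2r$ have volume bounded from below.

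Choose a maximal $4r$-separated set in $Z$. Let $\mathcal R$ be the complex whose simplices are its subsets of intrinsic diameter less than $20r$. By volume comparison, $\mathcal R$ is a $(d,C\vol(Z))$-complex. Represent its edges by paths in $Z$ of length less than $20r$. By (ii), its triangles then bound discs in $M$, so we get a homomorphism $\pi_1(\mathcal R)\to\pi_1(M)$. Approximating paths by chains of net points gives a surjection $\pi_1(Z)\to\pi_1(\mathcal R)$. The composition is the isomorphism of the lemma. Hence $\pi_1(\mathcal R)\cong\pi_1(M)$.

Every simple factor of $\mathrm{Isom}(S)^0$ has real rank at least $3$, so this group has property (T). By \cite[Theorem 1.5]{7s}, any sequence of irreducible $S$-manifolds whose volumes tend to infinity Benjamini--Schramm converges to $S$. In particular, the proportion of the volume occupied by the $\epsilon$-thin part tends to $0$. As $Z$ lies in that part, $\vol(Z)=o(\vol(M))$, uniformly in $M$.\qed

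\section{Some complements}\label{compl}

\subsection{A lower bound}
For a level $N$, the group $\Delta(N)$ is torsion free and has index $v\le N^C$. Its abelianization is finite and maps onto $\Delta(N)/\Delta(N^2)$, which has order $N^{\dim\G}$. By Hadamard's inequality, the torsion in the abelianization of a group with $L$ relators of length at most $3$ has order at most $3^L$. So $L\ge c\log v$ for these subgroups.

\subsection{Rational rank two}
For an odd prime $p$, the principal congruence subgroup $\Gamma(p)\le\SL_3(\Z)$ is torsion free, of index $v<p^8$. It has cohomological dimension $3$, Euler characteristic $0$, and $b_1=0$. By \cite{LSz}, $b_3\ge p^3$. Hence $b_2\ge p^3-1$, and every presentation has at least $v^{3/8}-1$ relators.

\subsection{Square-free level}
The factor $\log\log N$ in the exponent comes only from the number of abelian layers in Proposition \ref{eff}. If $\Gamma$ contains $\Delta(m)$ with $m$ square-free, we may take $N_0=(M_2m)^C$ in Section \ref{proofB}, and the number of layers is then bounded. So $\Gamma$ has a presentation of length at most $(\log 3m)^C$.

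\end{document}
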